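\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\vep}{\varepsilon}
\newcommand{\pa}{\partial}
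\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Random walls and the fractal Weyl law\\ for generic convex obstacles in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study resonances of the Dirichlet Laplacian outside three or more smooth strictly convex planar obstacles, none of which eclipses another. If the trapped set has dimension $2\de+1$, a strip below the real axis contains $O(r^{1+\de})$ resonances with real part up to $r$. The fractal Weyl conjecture predicts that this exponent is attained. We prove that it is attained, along a sequence $r\to\infty$, for Baire generic $C^\infty$ configurations with $\de<1/2$, in every strip wider than an explicit dynamical constant. The proof randomizes the wall in the eigenbasis of the Laplace--Beltrami operator and works with the boundary operator of Krein's resolvent formula. A very small rough randomization shows that a shortage of resonances forces late echoes to have low rank. A larger smooth randomization produces late echoes whose rank is almost $r^\de$.
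\end{abstract}

{\small\noindent MSC2020-classes: 35P25, 35B34, 81Q50, 37C83, 47B80}

\section{Introduction}

Our goal is a lower bound of fractal order for the number of resonances of a chaotic scatterer. The scatterer is a union of $J\ge3$ bounded convex domains $\Oc_1,\dots,\Oc_J\subset\RR^2$ with two properties.
\begin{itemize}
\item[(A1)] Each $\pa\Oc_j$ is a $C^\infty$ curve of positive curvature.
\item[(A2)] $\overline{\Oc_j}$ does not meet the convex hull of $\overline{\Oc_i}\cup\overline{\Oc_k}$ if $j\notin\{i,k\}$ (Ikawa's no-eclipse condition \cite{Ik}).
\end{itemize}
Resonances are the poles of the cut-off resolvent $(-\Delta-\la^2)^{-1}$ of the exterior Dirichlet problem, continued across the positive half-axis. Let $\Nc_\ga(r)$ be their number, with multiplicities, in the rectangle $1<\re\la<r$, $-\ga<\im\la<0$.

The trapped rays form a set of dimension $2\de+1$ in the unit cotangent bundle, where $0<\de<1$. Upper bounds in terms of this dimension go back to Sj\"ostrand \cite{Sj1}. Under (A1)--(A2), Nonnenmacher, Sj\"ostrand and Zworski \cite{NSZ} proved that
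\begin{equation}\label{e:upper}
\Nc_\ga(r)=O(r^{1+\de})\qquad\text{for every }\ga>0 .
\end{equation}
Lu, Sridhar and Zworski \cite{LSZ} conjectured, on the basis of computations for three discs, that $1+\de$ is the true exponent in wide enough strips; see also the survey \cite{No}. We prove in Theorem~\ref{t:main} that
\[
\limsup_{r\to\infty}\frac{\log\Nc_\ga(r)}{\log r}=1+\de
\]
for generic configurations with $\de<1/2$. The theorem says nothing about any particular configuration, such as exact discs, or about $\de\ge1/2$.

The starting point is the approach of Karabash \cite{Ka} to random acoustic boundary conditions. There the randomness is placed in the boundary $L^2$-space, conveniently in the eigenbasis of the Laplace--Beltrami operator, and is carried over to the spectrum by a Krein-type resolvent formula. We apply this scheme to the position of the wall. To first order, a displacement $v$ acts as the impedance condition $u+(v\cdot\nu)\pa_\nu u=0$. Every realization is nevertheless an ordinary Dirichlet problem, and the final statement involves no randomness.

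Section~\ref{s:main} states the main theorem and deduces it from two results on the rank of late echoes. The first of these is proved in Section~\ref{s:low}, the second in Sections~\ref{s:sel}--\ref{s:high}. Section~\ref{s:dis} discusses the limitations, and the Appendix contains the billiard estimates.

The lower bounds in strips that we know from the literature come from trace formulae and do not exceed linear growth. See \cite{Pe,ChP} for obstacles and \cite{GZ} for hyperbolic surfaces. A fractal exponent was obtained for the exactly solvable Walsh model of an open baker's map \cite{NZ}. The sharp bound $cr^2$ for planar obstacles \cite{Ch} counts resonances on a whole sheet, and the results for generic potentials in \cite{Cu} are also not localized to strips.

Several of our tools are borrowed. Sj\"ostrand \cite{Sj2} used complex symmetry to control small singular values by random multiplicative perturbations. Fractional moments of resolvents come from \cite{AM}. The geometric optics for many reflections follows \cite{Ik,Bu}. Our moment estimates are a rigorous form of the diagonal approximation \cite{Be}, with the action differences of \cite{SR}; weak noise is used to decouple WKB phases at logarithmic times in \cite{IV}. Section~\ref{s:sel} uses Kaufman's energy method for projections \cite{Kau}.

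\medskip
\textbf{Notation.} We write $\|\cdot\|_p$ for Schatten norms and $B^\top$ for the transpose without complex conjugation. By $\rk(B;t)$ we denote the least rank of an operator $B_0$ with $\|B-B_0\|_2\le t$. The positive constants $c,C$ may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$.

\section{Main results}\label{s:main}

\subsection{Configurations and the generic fractal Weyl law}

Let $\TT$ be the disjoint union of $J$ circles $\TT_j=\RR/2\pi\mathbb Z$. Let $\{e_i\}$ be the real trigonometric eigenbasis of its Laplace--Beltrami operator. A \emph{configuration} is an embedding $z\in C^\infty(\TT,\RR^2)$ such that the curves $z(\TT_j)$ bound obstacles satisfying (A1)--(A2). Its outer unit normal is $\nu$, and $d_{\min}$ is the least distance between two obstacles. Configurations form an open subset $\Cc$ of $C^\infty(\TT,\RR^2)$, which is a Baire space.

A \emph{word} is a sequence of letters from $\{1,\dots,J\}$ in which neighbours differ. Trapped billiard orbits correspond bijectively to bi-infinite words \cite{Mo}. Let $\mathcal J^u$ be the unstable Jacobian of the billiard map and $d$ the length of a flight. Then $\de$ is the number for which $-\de\log\mathcal J^u$ has zero pressure. With $\mu$ the equilibrium state of this potential, put
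\[
\beta=\frac{\int\log\mathcal J^u\,\dd\mu}{\int d\,\dd\mu},\qquad \ga_*=\frac{(1-\de)\beta}{2}.
\]
The numbers $\de,\beta,\ga_*$ are continuous in $z$, because $\log\mathcal J^u$ and $d$ depend continuously on $z$ as H\"older functions of the word.

\begin{thm}\label{t:main}
There is a residual subset of $\{z\in\Cc:\de(z)<1/2\}$ on which
\[
\limsup_{r\to\infty}\frac{\log\Nc_\ga(r)}{\log r}=1+\de\qquad\text{for all }\ga>\ga_* .
\]
\end{thm}

The proof is at the end of this section.

\begin{ex}
If $k_{\min}$ is the least curvature, the expansion per reflection is at least $1+2d_{\min}k_{\min}$. So $\de<1/2$ whenever $1+2d_{\min}k_{\min}>(J-1)^2$. In particular, the theorem applies to generic small deformations of three unit discs centred at the vertices of an equilateral triangle with side greater than $7/2$.
\end{ex}

\subsection{Dirichlet-to-Neumann maps and late echoes}

We work near a fixed $z_0\in\Cc$. For $\re\la>0$, let $S=S(\la,z)$ be the operator on $\TT$ with kernel $G_\la(z(s)-z(s'))$, where $G_\la(x)=\frac{\ii}{4}H_0^{(1)}(\la|x|)$. Krein's formula writes the Dirichlet resolvent as $R_0-R_0\Gamma^\top S^{-1}\Gamma R_0$, with $R_0$ the free resolvent and $\Gamma u=u\circ z$. By the jump relations,
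\begin{equation}\label{e:DtN}
S^{-1}=|z'|(\Lambda_{\rm int}+\Lambda_{\rm ext}).
\end{equation}
Here $\Lambda_{\rm int}f=\pa_\nu u$ for the interior solution with Dirichlet data $f$, and $\Lambda_{\rm ext}f=-\pa_\nu u$ for the outgoing exterior one.

Subscripts will denote blocks with respect to $\bigoplus_jL^2(\TT_j)$. Fix $\tau>0$ with $(J-1)\ee^{-\tau d_{\min}/2}<1$ near $z_0$. For a large $r$, a time $T=K\log r$, and $\om\in[r,2r]$, define operators in $L^2(\TT_1)$ by
\begin{equation}\label{e:W}
F=S_{12}(S^{-1})_{22}S_{21},\qquad
W(\om,z)=\int_{\om-\log r+\ii\tau}^{\om+\log r+\ii\tau}\ee^{-\ii\la T-(\la-\om)^2}F(\la,z)\,\dd\la .
\end{equation}
We call $W$ the \emph{echo}. It describes a pulse of frequency $\om$ that is sent from the first obstacle to the second and comes back from it at time $T$.

\begin{thm}[few resonances give low rank]\label{t:low}
Let $\alpha>0$ and $0<\ga'<\ga$. Assume that $\Nc_\ga(r)\le r^{1+\alpha}$ for all $r\ge r_0$ and all configurations in a neighbourhood of $z_0$. Then there are $A>0$ and a neighbourhood $\Uc$ of $z_0$ such that, for every $K>0$ and all sufficiently large $r$,
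\[
\frac1r\int_r^{2r}\rk\bigl(W(\om,z);\,r^A\ee^{-\ga'T}\bigr)\,\dd\om\le r^\alpha\log^2r,\qquad z\in\Uc .
\]
\end{thm}

The proof occupies Section~\ref{s:low}. It is essential that $A$ does not depend on $K$.

\subsection{Random walls with echoes of high rank}

Let $\Sigma\subset\TT_1$ be an arc around the point nearest to $\Oc_2$. We take it so short that, for $z$ near $z_0$, all segments from $z(\Sigma)$ to $\overline{\Oc_2}$ leave $\Oc_1$ uniformly transversally. Fix a nonzero $\chi\in C_c^\infty(\Sigma,[0,1])$. From now on $\de,\beta,\ga_*$ and $\mu$ refer to $z_0$.

\begin{thm}[moments of the echo]\label{t:high}
Assume $\de<1/2$. Let $\Uc$ be a neighbourhood of $z_0$, let $K\ge2/\beta$, and let $\vep>0$ be small. For large $r$ there exist
\begin{itemize}
\item a random $\om\in[r,2r]$ with density at most $C/r$,
\item random configurations $z^{(m)}\in\Uc$, $|m|\le r^\vep$, independent of $\om$,
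\item numbers $c_m$ with $\sum|c_m|\le C$,
\end{itemize}
such that $\wt W=\sum_mc_m\chi W(\om,z^{(m)})\chi$ satisfies
\[
\EE\|\wt W\|_2^2\ge r^{-C_*\vep}V,\qquad \EE\|\wt W\|_4^4\le r^{-\de+C_*\vep}V^2,\qquad V:=r^{-1}\ee^{-2\ga_*T}.
\]
Here $C_*$ is an absolute constant.
\end{thm}

The proof is given in Sections~\ref{s:sel}--\ref{s:high}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Take positive rational $\alpha,\ga,r_0$. In the open set $\{\alpha<\de<1/2,\ \ga_*<\ga\}\subset\Cc$, consider the configurations with $\Nc_\ga(r)\le r^{1+\alpha}$ for all $r\ge r_0$. Resonances move continuously with $z$ (see, e.g., \cite{Xi}) and are counted in an open rectangle, so this subset is relatively closed. In view of \eqref{e:upper}, it suffices to show that it has no interior point.

Suppose that $z_0$ is one. Choose $\ga'\in(\ga_*,\ga)$, take $A$ and $\Uc$ from Theorem~\ref{t:low}, and fix $K\ge2/\beta$ with $K(\ga'-\ga_*)\ge A+2$. Let $\wt W$ be given by Theorem~\ref{t:high}. Put $t=r^A\ee^{-\ga'T}\sum|c_m|$, so that $t^2\le Cr^{-3}V$. By Theorem~\ref{t:low}, $\EE\rk(\wt W;t)\le Cr^{\alpha+\vep}\log^2r$. The Cauchy--Schwarz inequality, applied to the first $\rk(\wt W;t)$ singular values and then to the expectation, gives
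\[
\EE\|\wt W\|_2^2\le\bigl(\EE\rk(\wt W;t)\bigr)^{1/2}\bigl(\EE\|\wt W\|_4^4\bigr)^{1/2}+t^2 .
\]
Letting $r\to\infty$ we get $\de\le\alpha+(3C_*+1)\vep$, which is false for small $\vep$.
\end{proof}

\section{Rough random walls and the proof of Theorem \ref{t:low}}\label{s:low}

All estimates of this section involve only a fixed number $k_0$ of derivatives of $z$. They are uniform in a small $C^{k_0}$-ball around $z_0$, and the exponents in the bounds $r^C$ are absolute.

\subsection{The boundary determinant and reciprocity}

Let $\Rc=\{r/2\le\re\la\le3r,\ -\ga-1\le\im\la\le\tau+1\}$. Put
\[
Q=\sqrt2\,(1-\pa_s^2)^{1/4},\qquad Y=QSQ=1+X,\qquad D(\la,z)=\det Y .
\]
Up to a smooth function, the kernel of a diagonal block of $S$ is
\[
-\tfrac1{4\pi}J_0(\la|z(s)-z(s')|)\,\log\bigl(4\sin^2\tfrac{s-s'}2\bigr),
\]
and the Bessel factor is $1+O((s-s')^2)$. The other blocks have smooth kernels. Hence $S-Q^{-2}$ has order $-3$, and
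\begin{equation}\label{e:X}
\|X\|_{H^\sigma\to H^{\sigma+2}}\le r^C\quad(|\sigma|\le5),\qquad \|X\|_1\le r^C,\qquad\log|D|\le r^C .
\end{equation}
The kernels extend holomorphically to complex $z$ with $\|\im z\|_{C^{k_0}}\le1/r$. The bounds \eqref{e:X} hold there, for $\la$ in any fixed neighbourhood of $\Rc$. By Cauchy's inequalities they also hold for the first two derivatives of $X$ in directions of $C^{k_0}$-norm at most $r^C$.

Let $z$ be real. On the line $\im\la=\tau$, \eqref{e:DtN} and the energy estimate give $\|Y^{-1}\|\le r^C$. Therefore $\log|D|=-\log|\det(1-Y^{-1}X)|\ge-r^C$ on this line. Subharmonicity and Jensen's formula now yield
\begin{equation}\label{e:L1}
\int_\Rc\bigl|\log|D|\bigr|\,\dd^2\la\le r^C,\qquad\#\{\la\in\Rc:D=0\}\le r^C .
\end{equation}

\begin{lem}\label{l:rec}
There is an absolute constant $C_1$ with the following property. Let $f_1,\dots,f_P$ be the vector fields $(e_i,0)$ and $(0,e_i)$ of frequency at most $r^{C_1}$. For real $z$ and non-real $\la\in\Rc$ with $D\neq0$,
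\[
\|Y^{-1}\|\le r^C\Bigl(|\im\la|^{-1}+\max_{i,j}|\pa_{f_i+f_j}^2\log D|^{1/2}\Bigr),
\]
where $\pa_v$ is the derivative in $z$ in the direction $v$.
\end{lem}

\begin{proof}
Put $M=\|Y^{-1}\|$ and $Z=XY^{-1}X$. Then
\[
Y^{-1}=1-X+Z,\qquad YZ=ZY=X^2,\qquad\|Z\|_{H^{-2}\to H^2}\le r^CM .
\]
We may assume $M\ge2+2\|X\|$, so that $\|Z\|\ge M/2$. The operator $QZQ$ maps $H^{-3/2}$ to $H^{3/2}$. Its kernel $E$ is symmetric because $S^\top=S$, and
\begin{equation}\label{e:E}
\|E\|_{C^{1/2}}\le r^CM,\qquad\max|E|\ge cM .
\end{equation}

The kernel of $\pa_vS$ is $(v(s)-v(s'))\cdot\nabla G_\la(z(s)-z(s'))$. Let $\mathcal Df$ be the boundary value of the gradient of the interior solution with Dirichlet data $f$. The operator $\mathcal D$ has order one and norm at most $r^C|\im\la|^{-1}$. By the jump relation, the principal value operator with kernel $\nabla G_\la$ equals $\mathcal DS-\nu/(2|z'|)$. Since $\nabla G_\la$ is odd, we obtain
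\[
\pa_vY=B_vY+YB_v^\top-U_v,\qquad B_v=Q(v\cdot\mathcal D)Q^{-1},\quad U_v=Qq_vQ,\quad q_v=\frac{v\cdot\nu}{|z'|}.
\]
Consequently,
\begin{equation}\label{e:ZZ}
Z(\pa_vY)Z=-ZU_vZ+ZB_vX^2+X^2B_v^\top Z .
\end{equation}
For directions $v_1,v_2$ of norm at most $r^C$,
\begin{align*}
\pa_{v_1}\pa_{v_2}\log D&=\tr(Y^{-1}\pa_{v_1}\pa_{v_2}Y)-\tr\bigl(Y^{-1}(\pa_{v_1}Y)Y^{-1}\pa_{v_2}Y\bigr)\\
&=-\tr\bigl(Z(\pa_{v_1}Y)Z\,\pa_{v_2}Y\bigr)+O(r^CM).
\end{align*}
Apply \eqref{e:ZZ} to $v_1$, permute cyclically, and apply it to $v_2$. Each error term contains only one $Z$, and it contains one of the trace class operators $\pa_vY$, $B_vX^2$, $U_vX^2$. The main term is $-\tr(U_{v_1}ZU_{v_2}Z)$. By the symmetry of $E$,
\[
\pa_{v_1}\pa_{v_2}\log D=-\iint q_{v_1}(s)q_{v_2}(s')E(s,s')^2\,\dd s\,\dd s'+O\bigl(r^CM|\im\la|^{-1}\bigr).
\]

Let $|E|$ be maximal at $(s_1,s_2)$. Let $v_i$ be the constant vector $|z'(s_i)|\nu(s_i)$ times the Fej\'er kernel of degree $\lfloor r^{C_1}\rfloor$ and mass one centred at $s_i$. If $C_1$ is large compared with the exponent in \eqref{e:E}, the double integral has modulus at least $cM^2$. Expanding $v_1,v_2$ in the fields $f_i$ and polarizing, we get the claim.
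\end{proof}

\subsection{Fractional moments and extrapolation}

Choose $k\ge k_0$ and a small $C^k$-ball around $z_0$ on which the hypothesis of Theorem~\ref{t:low} holds. Let $\Uc$ be the ball of half the radius, and fix $z\in\Uc$. Consider the random displacement
\[
v=r^{-A_0}\sum_{i\le P}\xi_if_i,\qquad\xi_i\ \text{independent and uniform in }[-1,1].
\]
We take $A_0=A_0(k)$ so large that, for complex $|t|\le r$, we have $\|tv\|_{C^k}\le r^{-2}$, and $\|Y(\la,z+tv)^{-1}\|\le r^C$ on $\im\la=\tau$. The second bound follows from the Neumann series. Let $m$ be an integer, to be chosen in terms of $K$.

\emph{Step 1.} Let $g$ be holomorphic in $|\zeta|<4$ with $\log|g|\le b$, and put $n=1+b-\log|g(0)|$. By Jensen's formula and the Borel--Carath\'eodory inequality, $(\log g)''=-\sum_l(\zeta-\zeta_l)^{-2}+O(n)$ in $|\zeta|\le1$, with $O(n)$ zeros $\zeta_l$. Hence
\[
\int_{-1}^1|(\log g)''|^{1/4}\,\dd\zeta\le Cn .
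\]
We apply this to $D(\la,\cdot)$ on lines in the direction $r^{-A_0}(f_i+f_j)$. We average over the base point of the line, in a cube enlarged in the coordinates $i,j$ only, and integrate over $\la$ using \eqref{e:L1}. Lemma~\ref{l:rec} then gives
\[
\EE\sum_{t=1}^m\int_\Rc\|Y(\la,z+tv)^{-1}\|^{1/2}\,\dd^2\la\le r^{A_1}
\]
for large $r$, where $A_1$ depends only on $k$. Fix a realization of $v$ for which the sum is at most $r^{A_1}$. The integrand is subharmonic off the zeros of $D$. So there is $A_2=A_2(k)$ such that, for $t=1,\dots,m$,
\begin{equation}\label{e:poly}
\|F(\la,z+tv)\|_2\le r^C\|Y(\la,z+tv)^{-1}\|\le r^{A_2}
\end{equation}
at the points of $\Rc$ whose distance from these zeros and from $\pa\Rc$ is at least $r^{-C}$.

\emph{Step 2.} The poles of $F$ are resonances. Indeed, for $y\in\TT_1$ the function $G_\la(\cdot-z(y))$ solves the Helmholtz equation in $\Oc_2$, so $\Lambda_{\rm int}S_{21}$ is holomorphic. Up to a holomorphic term, $\Lambda_{\rm ext}$ is the cut-off resolvent between two holomorphic factors.

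At a resonance $\la_0$ of multiplicity $n$, the singular part of the resolvent factors through $(\zeta-N_0)^{-1}$. Here $\zeta=\la^2-\la_0^2$ and $N_0$ is a nilpotent $n\times n$ matrix, as one sees by complex scaling \cite[Chapter 4]{DZ}. For holomorphic factors $\sum_aP_a\zeta^a$ and $\sum_bP'_b\zeta^b$, the residue of the product is
\[
\sum_{a,b}P_aN_0^{a+b}P'_b=\Bigl(\sum_aP_aN_0^a\Bigr)\Bigl(\sum_bN_0^bP'_b\Bigr).
\]
Thus the integrand in \eqref{e:W} has a residue of rank at most $n$.

By \eqref{e:L1}, the bound \eqref{e:poly} holds on some horizontal line with $\im\la\in(-\ga,-\ga')$. It also holds on two vertical lines, one on each side of $\om$, with $\log r\le|\re\la-\om|\le2\log r$. We move the contour in \eqref{e:W} onto these lines. The Gaussian makes everything but the bottom side $O(r^{-\infty})$. So, up to an error $r^{A_2+1}\ee^{-\ga'T}$, the rank of $W(\om,z+tv)$ is at most the number of resonances of $z+tv$ with $|\re\la-\om|\le2\log r$ and $\im\la>-\ga$. By hypothesis, the mean of this number over $\om\in[r,2r]$ is $O(r^\alpha\log r)$.

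\emph{Step 3.} The function $t\mapsto W(\om,z+tv)$ is holomorphic in $|t|\le r$, with Hilbert--Schmidt norm at most $r^{C+\tau K}$. Estimating its $m$-th finite difference by Cauchy's inequalities, we get
\[
W(\om,z)=\sum_{t=1}^m(-1)^{t-1}\binom mtW(\om,z+tv)+O(r^{C+\tau K-m}).
\]
Choose $m>C+(\tau+\ga)K$. Then Theorem~\ref{t:low} holds with $A=A_2+2$. \qed

\section{Billiard polygons and the selection of rays}\label{s:sel}

\subsection{Polygons}

Let $w=w_0\dots w_n$ be a word, $y\in\TT_{w_0}$ and $x\in\TT_{w_n}$. Let $L_w(y,x)$ be the least length of a polygon with vertices $z(s_j)$, where $s_j\in\TT_{w_j}$, $s_0=y$ and $s_n=x$. Its first and last sides may cross the end obstacles. By convexity and (A2), the minimizer is unique and obeys the reflection law at the inner vertices, where the angles with the normal satisfy $\cos\varphi_j\ge c$.

Let $d_j=|z(s_{j+1})-z(s_j)|$, and let $k_j$ be the curvature at $s_j$. The wave front curvatures $\kappa_j$ and the intensity $R_w$ of the beam from $z(y)$ are
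\begin{equation}\label{e:kappa}
\kappa_0=\infty,\qquad\kappa_j=\frac1{d_{j-1}+\kappa_{j-1}^{-1}}+\frac{2k_j}{\cos\varphi_j},\qquad R_w=\frac1{d_0}\prod_{j=1}^{n-1}\frac1{1+d_j\kappa_j}.
\end{equation}
Put $\rho(w)=\max_{y,x}R_w$, and $\rho=1$ for words with at most one letter.

Let $\Wc$ be the set of words that begin with $12$ and end with $21$. For $w\in\Wc$ and $x,y\in\Sigma$, the derivative of $L_w$ under a normal displacement $f\nu$ of the wall is $-\Psi_w[f]$, where
\[
\Psi_w[f]=f(y)\cos\varphi_0+2\sum_{j=1}^{n-1}f(s_j)\cos\varphi_j+f(x)\cos\varphi_n .
\]
All weights in this sum lie between two positive constants.

\begin{lem}\label{l:G}
The following statements hold locally uniformly in $z$. So do their versions for reversed words.
\begin{itemize}
\item[(G1)] The derivatives of $s_j$ and $\kappa_j$, $0<j<n$, of any fixed order in $y,x,z$ are bounded uniformly in $w$ and $j$. Those of $L_w$ and $\log R_w$ are $O(n)$. Each bound involves finitely many derivatives of $z$ and of the directions.
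\item[(G2)] $R_w\asymp\rho(w)$, $\rho(ww')\asymp\rho(w)\rho(w')$, and $c\ee^{-Cn}\le\rho(w)\le C\ee^{-cn}$. Moreover, $\pa_xs_j=O(\rho(w_j\dots w_n))$, and its derivatives obey the same bound with an extra factor $n^C$.
\item[(G3)] Let two polygons start at the same point, share the letters $w_0\dots w_t$, and continue with different letters. Then $|s_j-s_j'|\asymp\rho(w_j\dots w_t)$ for $1\le j\le t$, and their initial directions differ by $\asymp\rho(w_0\dots w_t)$.
\item[(G4)] Let $u$ be a sufficiently long word. Let $p,p'$ end with different letters and $f,f'$ begin with different letters, each of these four words having its own fixed endpoint. If $puf$ and $p'uf'$ are words, then
\[
|L_{puf}-L_{puf'}-L_{p'uf}+L_{p'uf'}|\asymp\rho(u).
\]
\item[(G5)] Two consecutive inner vertices, known to precision $\ell\ll1$, determine the next $c\log(1/\ell)$ letters, as far as the word goes.
\item[(G6)] The bounds on vertices in (G1)--(G3) extend to trapped orbits. For two bi-infinite words put $\varrho=|s_0-s_0'|+|s_1-s_1'|$. If $[-a,b]\ni0,1$ is a maximal interval on which they agree, then $\varrho\asymp\rho(w_{-a}\dots w_0)+\rho(w_0\dots w_b)$.
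\end{itemize}
\end{lem}

These are standard properties of dispersing billiards; the Appendix recalls the proofs. We also use two properties of Gibbs measures \cite{Bo,Yo}. First, the cylinder of $w$ has measure $\asymp\rho(w)^\de$. Hence
\begin{equation}\label{e:count}
\#\{w:\rho(w)\ge t\}\le Ct^{-\de},\qquad\mu\{w':\varrho(w,w')\le t\}\le Ct^{2\de}.
\end{equation}
Second, a Birkhoff average of a H\"older function over $n$ steps deviates from the mean by a fixed amount only on a set of measure $O(\ee^{-cn})$.

\subsection{A function on the wall that detects atypical rays}

The echo is dominated by rays that are less unstable than $\mu$-typical ones, and these rays may be too few to give the exponent $\de$. We shall filter them out. A displacement of the wall sees only the positions of reflections, and this is where the assumption $\de<1/2$ enters.

\begin{prop}\label{p:sel}
Let $\de<1/2$. There is $C_0$ such that, for every small $\eta>0$, every neighbourhood of $z_0$ contains a configuration $z_1$ with the following property. For some $\psi\in C^\infty(\TT,[0,1])$ and all large $T$, the polygons of $z_1$ with $w\in\Wc$ and $x,y\in\Sigma$ satisfy:
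\begin{itemize}
\item[(i)] if $|L_w-T|\le\eta T$ and $\Psi_w[\psi]\le5\eta T$, then $|\log\rho(w)+\beta T|\le C_0\eta T$;
\item[(ii)] at least $\ee^{(\de\beta-C_0\eta)T}$ words have $|L_w-T|\le C_0$ and $\Psi_w[\psi]\le\eta T$ for all $x,y$.
\end{itemize}
\end{prop}

\begin{proof}
Let $n$ be a large integer, which will be fixed before $T\to\infty$, and put $\ell=n^{-3/\de}$.

\emph{Step 1: few returns.} Let $\Gc$ be the set of bi-infinite words whose $z_0$-orbit has $|s_j-s_1|\ge\ell$ for all $j\ne1$ with $|j|\le n^2$. We claim that $\mu(\Gc)\to1$.

Let $j\ge j_0$, with $j_0$ large, and fix all letters with index at most $j$. By (G3), a change of the later letters moves $s_1$ by at most half as much as $s_j$. So all continuations with $|s_j-s_1|<\ell$ begin with one block, for which $\rho\le C\ell$. Thus $\mu\{|s_j-s_1|<\ell\}\le C\ell^\de=Cn^{-3}$. The case $j\le-j_0$ is symmetric.

For each of the remaining $j\neq1$, the pair $(s_1,s_j)$ gives local coordinates in phase space, because there are no conjugate points. Hence $s_j-s_1$ is locally strictly monotone along the stable curves or along the unstable ones. The conditional measures of $\mu$ on these curves have no atoms, so $\mu\{s_j=s_1\}=0$. This proves the claim.

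\emph{Step 2: transversality.} Let $w,w'\in\Gc$ satisfy $\ee^{-n}\le\varrho\le\ell^2$, with $\varrho$ computed for $z_0$. Put $g(z)=s_0-s_0'$. By (G6), the two words agree on a block of length $O(n)$ whose parts to the left and to the right of $0$ both have $\rho\le C\varrho$. Express $s_0$ through the vertices at the ends of this block. Then (G1) and (G2) show that, for some fixed $k_1$,
\begin{equation}\label{e:g}
|\pa_vg|\le n^C\varrho\|v\|_{C^{k_1}},\qquad|\pa_v\pa_{v'}g|\le n^C\varrho\|v\|_{C^{k_1}}\|v'\|_{C^{k_1}}\qquad\text{if }\|z-z_0\|_{C^{k_1}}\le1/n .
\end{equation}

Suppose that $|g(z_0)|\le\varrho/2$, so that $|s_1-s_1'|\ge\varrho/2$. Consider the displacement $f\nu$ with
\[
f(s)=(s-s_1)^2\chi_0((s-s_1)/\ell),
\]
where $\chi_0\in C_c^\infty(-\frac12,\frac12)$ equals $1$ near $0$. The variation $\dot s$ of an orbit solves $H\dot s=b$. Here $H$ is the Hessian of the length, and $b$ is the gradient of $2\sum_jf(s_j)\cos\varphi_j$ in the vertices. The entries of $H^{-1}$ decay exponentially, and $|(H^{-1})_{01}|\ge c$; see the Appendix.

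In the range $|j|<n^2$, the vector $b$ vanishes for $w$. For $w'$ it has $b_1=4(s_1'-s_1)\cos\varphi_1'+O(\varrho^2)$ and $b_0,b_2=O(\varrho^2)$, and no other nonzero entry in that range. Hence $|\pa_{f\nu}g(z_0)|\ge c\varrho$. Expand $f$ in the basis $\{e_i\}$ and bound the tail by \eqref{e:g}. We find $e_i$ of frequency at most $n^{C_2}$ with $|\pa_{e_i\nu}g(z_0)|\ge n^{-C}\varrho$.

Now let $z=z_0+n^{-C_3}\sum\xi_ie_i\nu$. The sum runs over frequencies at most $n^{C_2}$, and the $\xi_i$ are independent and uniform in $[-1,1]$. Take $C_3$ so large that $z$ lies in the given neighbourhood and, by \eqref{e:g}, the derivative just found changes by at most half of its size. Integrating in the corresponding $\xi_i$, we obtain
\begin{equation}\label{e:trans}
\PP\{|g(z)|\le\ee^{-n}\}\le n^C\ee^{-n}/\varrho .
\end{equation}
If $|g(z_0)|>\varrho/2$, then $|g(z)|\ge\varrho/4$ by \eqref{e:g}, and \eqref{e:trans} holds again. It is trivial for $\varrho<\ee^{-n}$. Since $2\de<1$, \eqref{e:count} and \eqref{e:trans} provide a realization $z_1$ with
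\begin{equation}\label{e:energy}
(\mu\times\mu)\bigl\{(w,w')\in\Gc^2:\ \varrho\le\ell^2,\ |g(z_1)|\le\ee^{-n}\bigr\}\le n^C\ee^{-2\de n}.
\end{equation}

\emph{Step 3: the function $\psi$.} For a bi-infinite word, take the shortest block $w_0\dots w_b$ with $\rho\le\ee^{-n}$. Call the word \emph{bad} if the least length of a polygon with this itinerary differs from $n/\beta$ by more than $\eta n$. These quantities refer to $z_0$; passing to $z_1$ changes the length and $\log\rho$ of the block by $O(1)$.

The function $\log\mathcal J^u-\beta d$ has mean zero, so the bad words have measure $O(\ee^{-c_\eta n})$. They are therefore covered by $O(\ee^{(2\de-c_\eta)n})$ two-sided cylinders whose halves have $\rho\asymp\ee^{-n}$. On each such cylinder, the position $s_0$ for $z_1$ varies by $O(\ee^{-n})$.

Choose $\psi$ equal to $1$ within distance $\ee^{-n}$ of the positions $s_0$ of bad words, and supported within distance $2\ee^{-n}$ of them. Its support is covered by $O(\ee^{(2\de-c_\eta)n})$ disjoint arcs $I$ of length at most $\ee^{-n}$. Split $\Gc$ into $O(\ell^{-4})$ sets $\Gc_a$ of $\varrho$-diameter at most $\ell^2$. By the Cauchy--Schwarz inequality and \eqref{e:energy},
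\[
\int\psi(s_0)\,\dd\mu\le1-\mu(\Gc)+\sum_{a,I}\mu(\Gc_a\cap\{s_0\in I\})\le1-\mu(\Gc)+n^C\ee^{-c_\eta n/2}.
\]
We fix $n\ge1/\eta$ so large that this is less than $\eta d_{\min}/4$.

\emph{Step 4: conclusion.} Extend a word as in (i) to a bi-infinite one, and call an index bad if the corresponding shift is bad. Except for $O(n)$ indices near the ends, every bad index contributes at least $c$ to $\Psi_w[\psi]$. So there are at most $C\eta T$ bad indices.

Read the word from the left, advancing by one letter at a bad index and by a whole block otherwise. A single letter contributes $O(1)$ to $\log\rho+\beta L$. A whole block contributes $O(\eta n)$, and there are $O(T/n)$ blocks. This gives (i).

For (ii), follow a trapped orbit of $z_1$ until its length first exceeds $T$. By the ergodic theorem for $\mu$, on a set of measure at least $1/2$ the resulting word has $\rho\le\ee^{-(\beta-C\eta)T}$ for $z_0$, and $2\sum\psi(s_j)\le3\eta T/4$. The Gibbs property shows that there are at least $c\,\ee^{\de(\beta-C\eta)T}$ such words. Adding boundedly many letters puts them into $\Wc$ and changes $L_w$ and $\Psi_w[\psi]$ by $O(1)$.
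\end{proof}

\section{Smooth random walls and the proof of Theorem \ref{t:high}}\label{s:high}

In this section $K$ is fixed, and $N$ is an arbitrarily large integer. A function is called \emph{tame} if it and each of its derivatives in the indicated variables are at most $r^{o(1)}$ in modulus, uniformly in the words involved.

\subsection{Geometric optics for the echo}

We need a known fact about a single obstacle satisfying (A1); see \cite[Appendix]{Ge} and \cite[Section 6]{NSZ}. Let $\im\la$ be fixed and $\re\la\to\infty$. Then:
\begin{itemize}
\item the outgoing Poisson operator is polynomially bounded;
\item it propagates the semiclassical wave front set of the data along outgoing straight rays, tangent rays included;
\item on non-glancing data it is given, up to $O(|\la|^{-\infty})$, by the series of geometric optics.
\end{itemize}
This rests on the propagation theorem of \cite{MS}. Each power of $\la$ requires finitely many derivatives of the boundary, so the estimates are uniform on compact subsets of $\Cc$.

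\begin{lem}\label{l:WKB}
Let $z$ range over a compact set near $z_0$. For $x,y\in\Sigma$ and $\om\in[r,2r]$, the kernel of $W$ is
\begin{equation}\label{e:WKB}
W(x,y)=\om^{-1/2}\ee^{-\ii\om T}\sum_w\ee^{\ii\om L_w(y,x)}R_w^{1/2}a_w+O(r^{-N}).
\end{equation}
The sum runs over $w\in\Wc$ with $|L_w-T|\le(\log r)^{2/3}$ at some fixed pair of endpoints. The amplitudes are tame in $x,y,\om/r,z$, and
\[
|a_w|=c_0\ee^{-(L_w-T)^2/4}+O(r^{-1/2}),\qquad c_0>0 .
\]
\end{lem}

\begin{proof}
Let $\im\la=\tau$, $\la\in\Rc$. Write $S=(1-\Mc)\bigoplus_jS_{jj}$. Then $\Mc_{jj}=0$, and $-\Mc_{kj}$ is the Poisson operator of $\Oc_j$ restricted to $\pa\Oc_k$. The operator $(1-\Mc)^{-1}$ is polynomially bounded by \eqref{e:DtN}. Also, $F(\cdot,y)=-\Mc_{12}(1-\Mc)^{-1}f_y$, where $f_y=G_\la(z(\cdot)-z(y))$ on $\TT_2$ and $f_y=0$ elsewhere.

For each word $w=12w_2\dots w_n$ we construct a function on $\TT_{w_n}$ of the form
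\[
u_w=\mathrm{const}\cdot(-1)^n\ee^{\ii\la L_w(y,\cdot)}R_w^{1/2}\sum_{l<N}\la^{-1/2-l}b_{w,l},\qquad b_{w,0}=1 .
\]
For $w=12$ it is the Hankel expansion of $f_y$.

The outgoing rays determined by $u_w$ are the reflections of the incident rays and, on the shadow side, their straight continuations. By (A2), the continuations and the nearly tangent reflected rays miss the other obstacles. Each point of another obstacle $\Oc_k$ lies on exactly one reflected ray, and the reflected beam has no caustics. Hence, in $H^1$,
\[
\Mc u_w=\sum_{k\ne w_n}u_{wk}+O\bigl(r^{C-N}n^{C_N}\ee^{-\tau nd_{\min}}\bigr).
\]
The leading transport equation produces the factor $R_{wk}^{1/2}$, and the higher ones give
\[
b_{wk,l}(y,x)=b_{w,l}(y,s_n)+\sum_{i<l}(\mathcal A_{l-i}b_{w,i})(y,s_n).
\]
Here $s_n=s_n(y,x)$, and the $\mathcal A_l$ are differential operators in $s_n$. Their coefficients depend smoothly on $x$ and on finitely many derivatives of $z$ and $\pa_sL_w$, and polynomially on derivatives of $\log R_w$.

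Iterating, we write $b_{w,l}$ as a sum of at most $n$ such terms, evaluated at the vertices $s_j(y,x)$. By (G1) and induction on $l$, every derivative of $b_{w,l}$ is polynomially bounded in $n$. By the choice of $\tau$ the sum over all words converges, and $(1-\Mc)\sum_wu_w=f_y+O(r^{C-N})$. Thus $F=-\sum_{w\in\Wc}u_w+O(r^{C-N})$.

Insert this into \eqref{e:W}. The words with $L_w\ge C_NT$ contribute $O(r^{-N})$, because of the factor $\ee^{-\tau(L_w-T)}$. There are polynomially many other words. For each of them, expand $\la^{-1/2-l}$ around $\om$ and extend the integral to the whole line. The integrals $\int\zeta^j\ee^{\ii\zeta(L_w-T)-\zeta^2}\dd\zeta$ equal $\ee^{-(L_w-T)^2/4}$ times polynomials in $L_w-T$. They are $O(r^{-\infty})$ if $|L_w-T|\ge\frac12(\log r)^{2/3}$. Renaming $N$, we get \eqref{e:WKB}.
\end{proof}

\subsection{The random configurations}

Take $z_1\in\Uc$ and $\psi$ from Proposition~\ref{p:sel}, with $\eta$ small compared with $\vep/K$ and with $|\de(z_1)-\de|\le\eta$. From now on $\nu$, $\rho$ and $\Psi_w$ refer to $z_1$. The symbols $\lesssim$ and $\gtrsim$ denote inequalities up to a factor $r^{C\vep}$, with an absolute $C$. By \eqref{e:count} for $z_1$,
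\begin{equation}\label{e:count2}
\#\{w:\rho(w)\ge t\}\lesssim t^{-\de}\qquad\text{for }r^{-\beta K-1}\le t\le C .
\end{equation}

Put $q=\exp\sqrt{\log r}$ and $a=d_{\min}/6$, and define
\[
z_\theta=z_1+r^{-3/4}\sum_{\text{frequency}\,\le q}\theta_ie_i\nu,\qquad z^{(m)}=z_\theta+\frac{ma}{rT}\,\psi\nu .
\]
The $\theta_i$ and $\om/r$ are independent, with fixed smooth densities compactly supported in $(-1,1)$ and $(1,2)$, respectively. We have $z^{(m)}-z_1=O(r^{-3/4+o(1)})$ in every $C^k$. So the $z^{(m)}$ lie in a compact subset of $\Uc$ for large $r$. For words of length $O(\log r)$, their values of $\rho$ are comparable with those for $z_1$.

Let $h(\xi)=\sum_{m\in\mathbb Z}c_m\ee^{-\ii m\xi}$ be a smooth function with $h=1$ for $|\xi|\le3a\eta$ and $h=0$ for $4a\eta\le|\xi|\le\pi$. This defines $\wt W$.

By (G1), the term of $w$ in \eqref{e:WKB} for $z^{(m)}$ equals
\[
\ee^{\ii\om L_w(z_\theta)}\,\ee^{-\ii m\xi_w}\,R_w(z_\theta)^{1/2}\,B_w(mr^{-1/2}),\qquad\xi_w=\frac{a\om}{rT}\Psi_w[\psi]+O(r^{-1/2}).
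\]
Here $\xi_w$ and $B_w(\sigma)$ are tame in $\sigma\in[-1,1]$ and $x,y,\om/r,\theta$. Our choice of $a$ ensures that $|\xi_w|\le2$. Expand $B_w$ in a Taylor polynomial at $0$, and use
\[
\sum_{|m|\le r^\vep}c_mm^l\ee^{-\ii m\xi}=(\ii\pa_\xi)^lh(\xi)+O(r^{-\infty}).
\]
We obtain
\begin{equation}\label{e:Wt}
\wt W(x,y)=\om^{-1/2}\ee^{-\ii\om T}\chi(x)\chi(y)\sum_{w\text{ active}}\ee^{\ii\om L_w(z_\theta)}R_w^{1/2}\wt a_w+O(r^{-N}).
\end{equation}
The amplitudes $\wt a_w=h(\xi_w)a_w+O(r^{-1/4})$ are tame. A word is called \emph{active} if it occurs in \eqref{e:WKB} and $\xi_w$ meets the support of $h$.

Put $\rho_*=\ee^{-\beta T}$ and $\Nc_*=\rho_*^{-\de}$, so that $V=r^{-1}\Nc_*\rho_*$. By Proposition~\ref{p:sel}\,(i) and \eqref{e:count2},
\begin{equation}\label{e:active}
r^{-\vep}\rho_*\le\rho(w)\le r^\vep\rho_*\le r^{-2+\vep}\ \text{ for active }w,\qquad\#\{\text{active words}\}\lesssim\Nc_* .
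\end{equation}
By Proposition~\ref{p:sel}\,(ii), there are $\gtrsim\Nc_*$ active words with $|\wt a_w|\ge c$ everywhere.

\subsection{Counting correlated rays}

Insert \eqref{e:Wt} into
\[
\EE\|\wt W\|_4^4=\EE\int\wt W(x,y)\overline{\wt W(x',y)}\,\wt W(x',y')\overline{\wt W(x,y')}\,\dd x\,\dd x'\dd y\,\dd y' .
\]
This gives a sum over quadruples of active words $w^1,\dots,w^4$, with endpoints $(y,x)$, $(y,x')$, $(y',x')$, $(y',x)$. For a quantity $f$ attached to a polygon, write $\Delta f=f^1-f^2+f^3-f^4$. The phase is $\om\Delta L$. There are polynomially many quadruples, so we may discard all contributions of size $O(r^{-\infty})$. This leaves three conditions.
\begin{itemize}
\item[(Q1)] $w^1,w^2$ have a common prefix, and $w^2,w^3$ a common suffix, with $\rho\le r^{-1+\vep}$.
\item[(Q2)] $|\Delta\Psi[e_i]|\le r^{-1/8}$ for all $e_i$ of frequency at most $q$.
\item[(Q3)] $|\Delta L(z_\theta)|\le r^{-1+\vep}$.
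\end{itemize}

To see (Q1), let $p$ be the longest common prefix of $w^1$ and $w^2$. If it is a whole word, use \eqref{e:active}. Otherwise $|\pa_y\Delta L|\asymp\rho(p)$, by (G3) and the choice of $\Sigma$. The higher $y$-derivatives are at most $r^{o(1)}\rho(p)$ by (G2). So repeated integration by parts in $y$ gives $O(r^{-\infty})$ when $\rho(p)>r^{-1+\vep}$. The suffix is treated in the same way with $x'$.

Next, fix the endpoints. The $\theta_i$-derivative of the phase is
\[
-\om r^{-3/4}\bigl(\Delta\Psi[e_i]+O(r^{-1/2})\bigr),
\]
and the higher ones are $O(r^{-1/2+o(1)})$. So the $\theta$-integral is negligible unless (Q2) holds. If (Q2) holds, fix $\theta$ as well. The $\om$-integral is then negligible unless (Q3) holds.

The same conditions apply to the pairs $w^1,w^2$ in $\EE\|\wt W\|_2^2$, with $x'=x$ and with $w^3,w^4$ omitted.

\begin{lem}\label{l:count}
Fix the endpoints and $\theta$. The number of active quadruples satisfying (Q1)--(Q3) is $\lesssim\Nc_*^2r^{-\de}$. The number of such pairs with $w^1\ne w^2$ is $\lesssim\Nc_*r^{-\de}$.
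\end{lem}

\begin{proof}
Put $\ell=q^{-1/2}$. Let $0\le g\le1$ be a bump of radius $\ell$ that equals $1$ at its centre. Its Fourier tail beyond frequency $q$ is uniformly $O(1/q)$, and active words have $O(\log r)$ letters. So (Q2) implies $\Delta\Psi[g]=o(1)$, uniformly in the centre. Since the weights in $\Psi$ are bounded below, every vertex of $w^2$ or $w^4$ lies within $\ell$ of a vertex of $w^1$ or $w^3$.

We use this through the following observation. Only $r^{o(1)}$ words of length $O(\log r)$ have polygons with all vertices within $2\ell$ of a given set of $O(\log r)$ points. Indeed, by (G5), each block of $c\sqrt{\log r}$ letters is determined by a choice of two of these points, and there are $O(\sqrt{\log r})$ blocks.

\emph{Case 1: one of $w^1,w^2$ is a prefix of the other.} There are $\lesssim\Nc_*$ choices of $w^1$, and then $\ee^{o(T)}$ choices of $w^2$. By (Q1), the word $w^3$ has a prescribed suffix with $\rho\le Cr^{-1+\vep}$. By (G2) and \eqref{e:count2}, this leaves $\lesssim\Nc_*r^{-\de}$ choices of $w^3$. Finally, there are $r^{o(1)}$ choices of $w^4$.

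For pairs this case does not occur. The longer polygon makes an extra excursion from $\Oc_1$ to $\Oc_2$ and back, so $|\Delta L|\ge c$ by the triangle inequality, contrary to (Q3).

\emph{Case 2: $w^1=puf$ and $w^2=puf'$, where $f,f'$ begin with different letters.} By (Q1) we may take $u$ to have $2\lceil C_4\sqrt{\log r}\rceil$ letters, with $C_4$ large. Then $\rho(u)=r^{-o(1)}$. Call the part of a polygon after the middle of $u$ its \emph{tail}.

By (G2), the vertices of $w^1$ and $w^2$ before their tails are so close that their contributions to $\Delta\Psi[g]$ cancel up to $o(1)$. Also, the vertices in the tail of $w^1$ depend on $p$ only up to $o(\ell)$. Thus the vertices of $w^4$ and of the tail of $w^2$ lie within $2\ell$ of a set of $O(\log r)$ points that is determined by $uf$ and $w^3$. Given $uf$ and $w^3$, there are therefore $r^{o(1)}$ choices of $(f',w^4)$, however $p$ varies.

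Fix an integer $\sigma$ and consider the quadruples with $\ee^{-\sigma-1}<\rho(p)\le\ee^{-\sigma}$. There are $O(\log r)$ relevant values of $\sigma$. By \eqref{e:count2} and \eqref{e:active}, there are $\lesssim\Nc_*\ee^{-\de\sigma}$ choices of $uf$ and $\lesssim\Nc_*$ choices of $w^3$.

Now fix $u,f,f',w^3,w^4$, and suppose that both $p$ and $p'$ are allowed. Subtracting the two instances of (Q3), we get
\[
|L_{puf}-L_{puf'}-L_{p'uf}+L_{p'uf'}|\le2r^{-1+\vep}.
\]
By (G4), the longest common suffix of $pu$ and $p'u$ has $\rho\le Cr^{-1+\vep}$. If this suffix is one of the two words, the same bound follows from (Q1). So all allowed words $pu$ end with one and the same word for which $\rho\le Cr^{-1+\vep}$. By \eqref{e:count2}, their number is $\lesssim\ee^{\de\sigma}r^{-\de}$.

The product of these counts is $\lesssim\Nc_*^2r^{-\de}$. For pairs, omit $w^3$ and $w^4$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:high}]
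By \eqref{e:Wt} and \eqref{e:active}, the integrand for each quadruple is $\lesssim r^{-2}\rho_*^2$. So Lemma~\ref{l:count} gives
\[
\EE\|\wt W\|_4^4\lesssim r^{-2}\rho_*^2\Nc_*^2r^{-\de}=r^{-\de}V^2 .
\]
In $\EE\|\wt W\|_2^2$, the terms with $w^1=w^2$ are nonnegative and add up to $\gtrsim r^{-1}\rho_*\Nc_*=V$. By Lemma~\ref{l:count}, the other terms add up to $\lesssim r^{-\de}V$ in modulus. This is negligible for small $\vep$.
\end{proof}

\section{Discussion and additional remarks}\label{s:dis}

\subsection{Why the result is generic}

High rank of the echo does not by itself produce resonances. A nilpotent Jordan block has powers of high rank and no nonzero eigenvalue. Section~\ref{s:low} shows that this situation cannot persist on an open set of walls. The Baire argument then supplies only a sequence of frequencies, and we do not obtain $\Nc_\ga(r)\ge cr^{1+\de}$ for all large $r$.

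The order of the constants matters. The rough perturbation costs a factor $r^A$, where $A$ grows with the required smoothness. Any such cost is absorbed by taking $K$ large, because Theorem~\ref{t:high} holds for every $K$ with the same rate $\ga_*$. For this reason the width of the strip does not depend on the smoothness, and the theorem holds in $C^\infty$.

\subsection{The restrictions on $\de$ and $\ga$}

The assumption $\de<1/2$ is used only in \eqref{e:energy}. For $\de>1/2$, the trapped set of the billiard map has larger dimension than the wall. We do not know whether positions of reflections can still single out the measure $\mu$. We also do not claim that $\ga_*$ is the least width for which the exponent $1+\de$ appears.

\appendix
\section{Appendix: Proof of Lemma \ref{l:G}}

For the background on dispersing billiards we refer to \cite{CM,Mo}.

(G1) Let $\xi_j$ be the arc length variation of the $j$-th vertex, multiplied by $(-1)^j\cos\varphi_j$. In these variables the Hessian of the length is
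\[
\sum_j\frac{(\xi_{j+1}-\xi_j)^2}{d_j}+\sum_j\frac{2k_j}{\cos\varphi_j}\,\xi_j^2 .
\]
It is tridiagonal and uniformly diagonally dominant, with negative off-diagonal entries. So its inverse is bounded in $\ell^\infty$ and decays exponentially, and its entries next to the diagonal are bounded below. The implicit function theorem in $\ell^\infty$ gives the bounds for $s_j$. The recursion \eqref{e:kappa} is a uniform contraction, which gives the bounds for $\kappa_j$.

(G2) The numbers $\kappa_j$, $j\ge1$, lie between positive constants and depend exponentially weakly on distant vertices. This gives the claims about $\rho$. The others follow from (G1) and the beam spreading formula
\begin{equation}\label{e:beam}
\pa_xs_j=\pm\frac{|z'(x)|\cos\varphi_n}{|z'(s_j)|\cos\varphi_j}\prod_{i=j}^{n-1}\frac1{1+d_i\kappa_i},\qquad1\le j<n .
\end{equation}

(G3) The outgoing direction at $s_t$ is a Lipschitz function of $s_t$. By (A2), rays that go to different obstacles are uniformly separated in phase space, so $|s_t-s_t'|\ge c$. The two points are joined by an arc which the beam hits from outside with $\cos\varphi\ge c$. Integrate \eqref{e:beam}, and its analogue for the initial direction, along this arc.

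(G4) Split the four polygons at the middle letter of $u$. Let $\phi_p(s),\phi_{p'}(s)$ be the least lengths of the parts before the vertex $s$, and $\phi_f(s),\phi_{f'}(s)$ those of the parts after it. Since $u$ is long, the four middle vertices are close to each other. They lie in a non-grazing arc on which the four sums $\phi_p+\phi_f,\dots,\phi_{p'}+\phi_{f'}$ are uniformly convex. For $a,b\in[0,1]$ put
\[
\Phi=(1-a)\phi_p+a\phi_{p'}+(1-b)\phi_f+b\phi_{f'},\qquad m(a,b)=\min_s\Phi ,
\]
the minimum being taken over this arc. At the minimizer,
\[
\pa_a\pa_bm=-\frac{(\phi_{p'}-\phi_p)'\,(\phi_{f'}-\phi_f)'}{\Phi''}.
\]
By (G3), the two factors in the numerator do not vanish, and they are comparable with the values of $\rho$ on the two halves of $u$. Integrate over $[0,1]^2$.

(G5) Two consecutive inner vertices determine a point of phase space. Along non-grazing reflections the billiard map is uniformly Lipschitz, and by (A2) nearby rays cannot go to different obstacles.

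(G6) Pass to the limit of long words in the estimates above. The stable and unstable directions are uniformly transversal, which gives the formula for $\varrho$. \qed

\end{document}
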